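# Non-vanishing of adjoint and standard L-functions of GL(n)

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $F$ be a number field and $n\ge2$. Yang showed that some cuspidal representation $\pi$ of $\mathrm{GL}_n$ over $F$ has $L(1/2,\pi\times\tilde\pi)\ne0$, provided some degree $n$ extension of $F$ has a non-zero central zeta value. We prove non-vanishing of adjoint $L$-functions with no such hypothesis, at any point of the critical strip, and simultaneously with the standard $L$-function. Finitely many supercuspidal components may be prescribed. We first obtain an exact formula for a weighted first moment of $L(s,\pi\times\tilde\pi)$. Poisson summation on $n\times n$ matrices then gives the mixed moment with $L(s_1,\pi)$, with a power saving in the level.

## 1. Introduction

### 1.1. Background

Let $\pi$ be a unitary cuspidal automorphic representation of $\mathrm{GL}_n$ over a number field $F$. We write $\Lambda$ for an Euler product over all places, and $\Lambda_F$ for the complete zeta function of $F$. The adjoint $L$-function of $\pi$, of degree $n^2-1$, is
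$$\Lambda(s,\pi,\mathrm{Ad})=\Lambda(s,\pi\times\tilde\pi)/\Lambda_F(s).$$
It has no zero outside the strip $0<\Re s<1$. We ask whether, at a given point of this strip, it is non-zero for infinitely many $\pi$.

For $n=2$ this is a question about symmetric squares. It was studied in [KS], [Bl] and [Kh], and the mixed moment with the standard $L$-function in [BBFR]. For general $n$, results on Rankin–Selberg $L$-functions such as [JN] keep one of the two representations fixed. They do not apply to $\pi\times\tilde\pi$.

### 1.2. The Jacquet–Zagier identity

Zagier [Za] and Jacquet–Zagier [JZ] integrated an automorphic kernel for $\mathrm{GL}_2$ against an Eisenstein series. The functions $\Lambda(s,\pi\times\tilde\pi)$ appear on the spectral side, and Dedekind zeta functions appear on the geometric side. Flicker [Fl] and Yang [Ya] extended this identity to $\mathrm{GL}_n$.

The closest earlier result is in [Ya]: if $\zeta_E(1/2)\neq0$ for some extension $E/F$ of degree $n$, then $L(1/2,\pi\times\tilde\pi)\ne0$ for some cuspidal $\pi$. The hypothesis is itself a non-vanishing problem, treated for cubic fields in [SST]. It is expected to fail whenever $\zeta_F(1/2)=0$. We know of no published unconditional result covering every $n$.

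### 1.3. Our main results

**Theorem 1.1.** *Let $F$ be a number field, let $n\geq2$, and let $s_1,s_2$ be complex numbers with real parts in $(0,1)$. Let $S_0$ be a finite set of finite places, and for $v\in S_0$ let $\sigma_v$ be a supercuspidal representation of $\mathrm{GL}_n(F_v)$. There are infinitely many unitary cuspidal representations $\pi$ of $\mathrm{GL}_n(\mathbb A_F)$, no two of which are twists of one another, such that:*

1. *$\pi_v$ is an unramified twist of $\sigma_v$ for every $v\in S_0$;*
2. *$\Lambda(s_1,\pi)\ne0$;*
3. *$s_2$ is not a zero of $\Lambda(s,\pi,\mathrm{Ad})$.*

Since $\zeta(1/2)\ne0$, we obtain the following special case.

**Corollary 1.2.** *For every $n\ge2$, infinitely many twist classes of cuspidal representations of $\mathrm{GL}_n$ over $\mathbb Q$ contain a member $\pi$ with*
$$\Lambda(1/2,\pi)\,\Lambda(1/2,\pi\times\tilde\pi)\neq0 .$$

Both follow from Theorem 4.1, which evaluates two first moments over representations of principal level $M$. The moment of $\Lambda(s,\pi\times\tilde\pi)$ is computed exactly, for all $s\neq 0,1$. The moment of its product with the standard $L$-function is computed asymptotically. At the central point the relative error is $O(M^{-dn(n+1)/4})$, where $d=[F:\mathbb Q]$.

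### 1.4. The method and its antecedents

We use test functions for which no field extension occurs on the geometric side. A large level leaves only unipotent elements, and a support condition at one auxiliary place leaves a single orbit. Its contribution is a product of $n$ Tate integrals.

To insert the standard $L$-function, we replace the test function by a Schwartz function on matrices, following Godement–Jacquet [GJ]. Cuspidality at one place removes the singular matrices from both sides of the Poisson formula. The substitution $\gamma=1+M(\gamma'-1)$ then converts the error term at level $M$ into an integral of fixed level.

Several of these devices have a history. Supercuspidal and regularly supported test functions come from the simple trace formula of Deligne and Kazhdan, and are used in [Fl]. Exact averages in large level occur in [MR]. Regular nilpotent orbits for a pair (matrix, vector) play a similar part in the Jacquet–Rallis trace formula [Zh].

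### 1.5. Scope of the results

We do not obtain a positive proportion of non-vanishing. We also do not prove that $\Lambda(s,\pi,\mathrm{Ad})$ is entire. So assertion (3) allows a pole at $s_2$, which is possible only if $\Lambda_F(s_2)=0$.

Assertion (3) concerns the complete $L$-function. It passes to the finite part whenever the archimedean factor of $\Lambda(s,\pi\times\tilde\pi)$ is regular at $s_2$, for instance if $\pi_\infty$ is tempered. Assertion (2) always holds for the finite part as well.

## 2. Godement–Jacquet kernels and their periods

### 2.1. Notation

Put $G=\mathrm{GL}_n$, $d=[F:\mathbb Q]$ and $\ell=n(n-1)/2$. Let $K_v$ be the standard maximal compact subgroup of $G_v=G(F_v)$. At finite places we give $K_v$ volume $1$. We write $\zeta_v$ for the local factors of $\Lambda_F$, and fix a non-trivial character $\psi$ of $\mathbb A/F$.

A real number $a>0$ is identified with the matrix which is the scalar $a$ at every archimedean place and $1$ elsewhere. Thus $|\det a|=a^{dn}$ and $G(\mathbb A)=\mathbb R_{>0}\times G(\mathbb A)^1$. We decompose the measure as $d^\times a\,dg$.

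Let $R$ be the regular representation on $L^2([G])$, where $[G]=G(F)\backslash G(\mathbb A)^1$. The letter $\pi$ runs over the cuspidal representations which are trivial on $\mathbb R_{>0}$.

### 2.2. Poisson summation for cuspidal functions

**Definition 2.1.** Let $v$ be finite. A function $f\in C_c^\infty(G_v)$ is *cuspidal* if $\int_Uf(xuy)\,du=0$ for all $x,y\in G_v$ and every unipotent radical $U$ of a proper parabolic subgroup.

We extend such a function by zero to $\mathrm{Mat}_n(F_v)$. Fourier transforms of functions on matrices are taken with respect to $\psi(\operatorname{tr}XY)$. The next lemma is classical. The stabilizer argument that we use appears over finite fields in [KMS, §3].

**Lemma 2.2.** *If $f$ is cuspidal, then $\hat f$ vanishes on singular matrices.*

*Proof.* Let $Y$ be singular, and choose a hyperplane containing its image. The transvections fixing this hyperplane pointwise form the unipotent radical $U$ of a maximal parabolic subgroup, and $uY=Y$ for $u\in U$. Up to a constant,
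$$\hat f(Y)=\int_{G_v}f(g)\,\psi(\operatorname{tr}gY)\,|\det g|^n\,dg .$$
The last two factors are right $U$-invariant, so the integral is zero. ∎

*In the rest of this section, $\varphi=\varphi_\infty\otimes\varphi_{\rm fin}$ is a Schwartz function on $\mathrm{Mat}_n(\mathbb A)$, where $\varphi_{\rm fin}$ is a fixed pure tensor with at least one cuspidal component.*

For $a>0$ and $g\in G(\mathbb A)^1$, put $\varphi_a(g)=\varphi(ag)$. As $\varphi$ vanishes on singular rational matrices and their translates, the kernel of $R(\varphi_a)$ is
$$\mathcal K_{\varphi,a}(x,y)=\sum_{\gamma\in\mathrm{Mat}_n(F)}\varphi(ax^{-1}\gamma y).$$
The cuspidal component forces $R(\varphi_a)$ and its adjoint to have image in $L^2_{\rm cusp}([G])$.

**Lemma 2.3.** *For every $m>0$ there is a continuous seminorm $\nu$ on $\mathcal S(\mathrm{Mat}_n(F_\infty))$ such that*
$$\|R(\varphi_a)\|\le\nu(\varphi_\infty)\min(a,a^{-1})^m\qquad(a>0).$$

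*Proof.* Let $t>n$, and put $\varphi^+=(1+\|\cdot\|)^{-m'}\otimes|\varphi_{\rm fin}|$. For $m'$ large, the integral
$$\int_{G(\mathbb A)}\varphi^+(g)|\det g|^t\,dg=\int_0^\infty\|\varphi_b^+\|_{L^1}\,b^{dnt}\,d^\times b$$
is finite. Since $\|\varphi_b^+\|_{L^1}$ is non-increasing in $b$, restricting to $a/2\le b\le a$ gives $\|\varphi^+_a\|_{L^1}\ll a^{-dnt}$. Now $|\varphi|$ is at most $\varphi^+$ times a seminorm of $\varphi_\infty$, and $t$ is arbitrary. This proves the bound for $a\ge1$.

For $a\le1$, the Poisson formula gives
$$\mathcal K_{\varphi,a}(x,y)=a^{-dn^2}\sum_{\gamma\in\mathrm{Mat}_n(F)}\hat\varphi(a^{-1}y^{-1}\gamma x).$$
By Lemma 2.2, only invertible $\gamma$ contribute. So $R(\varphi_a)$ is $a^{-dn^2}$ times the transpose of $R(\hat\varphi_{1/a})$. We conclude by applying the $L^1$ bound above to $\hat\varphi$. ∎

### 2.3. Periods against an Epstein series

Fix a factorizable Schwartz function $\Phi$ on the space $\mathbb A^n$ of row vectors, which is the standard Gaussian at every archimedean place. For $x\in[G]$ and $\Re s>1$, put
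$$E(x,s)=\int_0^\infty\sum_{w\in F^n\setminus\{0\}}\Phi(awx)\,a^{dns}\,d^\times a .$$
This series continues holomorphically to $s\ne0,1$. It has moderate growth in $x$, locally uniformly in $s$.

Let $K_{\rm fin}$ be a compact open subgroup under which $\varphi_{\rm fin}$ is bi-invariant. Let $\Delta=1-\sum X_i^2$, where $(X_i)$ is a basis of the Lie algebra of $G(F_\infty)^1$, orthonormal for $\Re\operatorname{tr}(XY^*)$. For each $\pi$, choose an orthonormal basis $\mathcal B_\pi$ of $\pi^{K_{\rm fin}}$ made of $K_\infty$-isotypic vectors. These satisfy $\Delta\phi=\lambda_\phi\phi$ with $\lambda_\phi\ge1$.

We use the rapid decay of cusp forms ([MW, §I.2], combined with the Sobolev inequality) in the following form. For every $c\geq0$ there is an $m$ such that, on a fixed Siegel set,
$$\|x\|^c\,|\phi(x)|\ll\|\Delta^m\phi\|_2\tag{2.1}$$
for all smooth vectors $\phi\in L^2_{\rm cusp}([G])^{K_{\rm fin}}$. Taking $c=0$ and dualizing gives $\sum_\phi\lambda_\phi^{-2m}|\phi(x)|^2\ll1$. As $[G]$ has finite volume, $\sum_\phi\lambda_\phi^{-2m}$ converges.

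Define
$$\mathcal P_\pi(\varphi_a,s)=\sum_{\phi\in\mathcal B_\pi}\int_{[G]}R(\varphi_a)\phi(x)\,\overline{\phi(x)}\,E(x,s)\,dx,$$
$$J(\varphi,a,s)=\int_{[G]}\mathcal K_{\varphi,a}(x,x)\,E(x,s)\,dx .$$

**Proposition 2.4.** *We have $J(\varphi,a,s)=\sum_\pi\mathcal P_\pi(\varphi_a,s)$. For every compact set $\Omega\subset\mathbb C\setminus\{0,1\}$ and every $m>0$, there is a continuous seminorm $\nu$ such that*
$$\sum_\pi\sup_{s\in\Omega}|\mathcal P_\pi(\varphi_a,s)|\le\nu(\varphi_\infty)\min(a,a^{-1})^m .$$

*Proof.* The operator $\Delta$ acts continuously on $\mathcal S(\mathrm{Mat}_n(F_\infty))$ through right multiplication, and it commutes with dilations. For every integer $m'\geq0$,
$$R(\varphi_a)\phi=\lambda_\phi^{-m'}R\big((\Delta^{m'}\varphi)_a\big)\phi .\tag{2.2}$$
By (2.1) and (2.2), the series $\sum_\phi R(\varphi_a)\phi(x)\overline{\phi(y)}$ converges absolutely and uniformly. Its sum is a continuous kernel for $R(\varphi_a)$, so it equals $\mathcal K_{\varphi,a}(x,y)$.

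By (2.1), there is an $m_0$ such that $\|\phi E(\cdot,s)\|_2\ll\lambda_\phi^{m_0}$ for $s\in\Omega$. Hence
$$\int_{[G]}|R(\varphi_a)\phi|\,|\phi|\,|E(\cdot,s)|\ll\lambda_\phi^{m_0-m'}\,\big\|R\big((\Delta^{m'}\varphi)_a\big)\big\| .$$
For $m'$ large the right side is summable over $\phi$. This justifies termwise integration, and Lemma 2.3 gives the estimate. ∎

**Lemma 2.5.** *At any point $s_0\ne0,1$, the order of vanishing of $\mathcal P_\pi(\varphi_a,s)$ is at least that of $\Lambda(s,\pi\times\tilde\pi)$.*

*Proof.* For $K_\infty$-finite $\phi,\phi'\in\pi$, the integral $\int_{[G]}\phi'\bar\phi E(\cdot,s)$ is a Rankin–Selberg integral for $\pi\times\tilde\pi$. Its quotient by $\Lambda(s,\pi\times\tilde\pi)$ is entire ([JPSS], [JS]; see [Co]).

This integral is bounded by $\|\phi'\|_2\|\phi E(\cdot,s)\|_2$. The vanishing at $s_0$ therefore persists under $L^2$-limits in $\phi'$. It also persists under the locally uniformly convergent sum over $\phi$. ∎

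## 3. The regular unipotent zeta integral

Let $e_1,\dots,e_n$ be the standard row vectors. Let $X_0$ be the nilpotent matrix with $e_iX_0=e_{i+1}$ for $i<n$ and $e_nX_0=0$, and put $u_0=1+X_0$.

For a matrix $X$ and a row vector $w$, let $C(X,w)$ be the matrix with rows $w,wX,\dots,wX^{n-1}$. Then
$$C(g^{-1}Xg,wg)=C(X,w)\,g,\qquad C(X_0,e_1)=1.\tag{3.1}$$
So, over any field, the pairs $(X,w)$ with $X$ nilpotent and $C(X,w)$ invertible form one free $G$-orbit, that of $(X_0,e_1)$.

*In this section $v$ is any place, $f\in C_c^\infty(G_v)$, and $\Phi\in\mathcal S(F_v^n)$.* We set
$$Z_v(s)=\int_{G_v}f(g^{-1}u_0g)\,\Phi(e_1g)\,|\det g|^s\,dg,\qquad z_j=1+j(s-1)\quad(1\le j\le n).$$

### 3.1. Reduction to Tate integrals

For $Y$ strictly upper triangular and $w\in F_v^n$, put $x_j=Y_{n-j,\,n-j+1}$ for $j<n$, and $x_n=w_1$. Integrate
$$f\big(k^{-1}(1+Y)k\big)\,\Phi(wk)$$
over $k\in K_v$ and over all the other coordinates of $Y$ and $w$. The result is a Schwartz function $\Xi(x_1,\dots,x_n)$.

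**Lemma 3.1.** *For $\Re s>1$, the integral $Z_v(s)$ converges absolutely, and*
$$Z_v(s)=c_v\int\Xi(x_1,\dots,x_n)\prod_{j=1}^n|x_j|^{z_j}\,d^\times x_j,$$
*where $c_v>0$ depends only on the measures. In particular, the function $Z_v^\natural(s)=Z_v(s)\prod_j\zeta_v(z_j)^{-1}$ is entire.*

*Proof.* Write $g=bk$, with $b$ in the upper triangular Borel subgroup $B$. Then $dg=d_lb\,dk$, where $d_lb$ is a left Haar measure.

The map $b\mapsto(Y,w)=(b^{-1}X_0b,e_1b)$ is a bijection from $B$ onto the open set $x_1\cdots x_n\neq0$. Its inverse is $(Y,w)\mapsto C(Y,w)$. In particular $\det b=\prod_jx_j^j$.

Let $\delta$ be the modulus character of $B$. Right multiplication by $b'$ multiplies $d_lb$ by $\delta(b')^{-1}$. It multiplies $dY\,dw$ by $\delta(b')^{-1}|\det b'|$. Hence $dY\,dw$ is a constant multiple of $|\det b|\,d_lb$, which gives the formula. The last assertion is Tate's local theory [Ta]. ∎

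### 3.2. Three elementary choices of data

**Lemma 3.2.**

1. *Let $v$ be finite, $M\in\mathfrak o_v\setminus\{0\}$, and $\Phi=\mathbf 1_{\mathfrak o_v^n}$. Let $f$ be the characteristic function of $K_v\cap(1+M\,\mathrm{Mat}_n(\mathfrak o_v))$. Then $Z_v^\natural(s)=|M|_v^{\ell s}$.*
2. *Let $v$ be finite, and let $f$ and $\Phi$ be the characteristic functions of $u_0+\mathfrak p_v\mathrm{Mat}_n(\mathfrak o_v)$ and $e_1+\mathfrak p_v\mathfrak o_v^n$. Then $Z_v(s)$ is a positive constant. Moreover, if $f(g^{-1}\gamma g)\Phi(wg)\ne0$, then $C(\gamma-1,w)$ is invertible.*
3. *Let $v$ be archimedean, $\Phi$ the Gaussian, and $s_0\in\mathbb C$. There is an $f\in C_c^\infty(G_v)$ with $Z_v^\natural(s_0)\neq0$.*

*Proof.* (1) For $M=1$, Lemma 3.1 shows that $Z_v^\natural$ is constant. Letting $s\to+\infty$ shows that this constant is $\mathrm{vol}(K_v)=1$. In general, substitute $MY$ for $Y$. This contributes the factor $|M|^{\ell}|M|^{\ell(s-1)}$.

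(2) If $f(g^{-1}\gamma g)\Phi(wg)\ne0$, then (3.1) shows that $C(\gamma-1,w)\,g$ is integral and congruent to $1$ modulo $\mathfrak p_v$. This proves the second assertion. Taking $(\gamma,w)=(u_0,e_1)$, we see that the integrand of $Z_v$ is the characteristic function of $1+\mathfrak p_v\mathrm{Mat}_n(\mathfrak o_v)$.

(3) Replace $f(1+X)$ by a Schwartz function $\Psi(X)$ on $\mathrm{Mat}_n(F_v)$. By Lemma 3.1, $Z_v^\natural(s_0)$ is a tempered distribution in $\Psi$. It is non-zero on the standard Gaussian, for which $\Xi$ is a Gaussian. So it is non-zero on some $\Psi$ of compact support. Take $f(g)=\Psi(g-1)\beta(\det g)$, with $\beta\in C_c^\infty(F_v^\times)$ and $\beta(1)=1$. ∎

### 3.3. Supercuspidal data

**Proposition 3.3.** *Let $v$ be finite, and let $\sigma$ be a supercuspidal representation of $G_v$. There are $f$ and $\Phi$ such that:*

1. *$f$ is cuspidal and supported on $\{|\det g|=1\}$;*
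2. *every irreducible representation on which $f$ acts non-trivially is an unramified twist of $\sigma$;*
3. *$Z_v^\natural(s)\neq0$ whenever $\Re s<1$.*

*Proof.* After an unramified twist, $\sigma$ is unitary. Let $N$ be the upper unitriangular group, and put $\psi_N(u)=\psi(\sum_i u_{i,i+1})$. Realize $\sigma$ in its $\psi_N$-Whittaker model.

Let $P$ be the stabilizer of the column vector ${}^te_1$. It is the image of the usual mirabolic subgroup under an automorphism of $G_v$ preserving $N$. By [GK], the restrictions of Whittaker functions to $P$ make up $C_c^\infty(N\backslash P,\psi_N)$. Choose $W$ whose restriction to $P$ is non-zero and supported on $\{|\det|=1\}$. Put
$$f(g)=\langle W,\sigma(g)W\rangle\,\mathbf 1_{|\det g|=1}.$$
This truncated matrix coefficient satisfies (1) and (2).

By uniqueness of Whittaker functionals,
$$\int_Nf(g^{-1}ug)\,\psi_N(u)\,du=c\,|W(g)|^2,\tag{3.2}$$
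and the constant $c$ is non-zero (see [LM, §4]).

Now apply Tate's functional equation in each variable of Lemma 3.1. Since $1-z_j=j(1-s)$, the function $Z_v^\natural(s)$ is a nowhere vanishing entire function times
$$\prod_{j=1}^n\zeta_v\big(j(1-s)\big)^{-1}\cdot\int\hat\Xi(\xi_1,\dots,\xi_n)\prod_{j=1}^n|\xi_j|^{j(1-s)}\,d^\times\xi_j .\tag{3.3}$$
For $\Re s<1$ the integral converges absolutely, and the product in front of it is non-zero.

Parametrize the $\xi_j$ by a diagonal matrix $t$, through $\xi_j=t_{n-j}/t_{n-j+1}$ for $j<n$ and $\xi_n=t_1^{-1}$. Then $\prod_j\xi_j^j=(\det t)^{-1}$. View $\hat\Phi$ as a function on column vectors. The definition of $\Xi$ gives
$$\hat\Xi(\xi)=\delta(t)^{-1}\int_{K_v}\Big(\int_Nf\big((tk)^{-1}u\,tk\big)\psi_N(u)\,du\Big)\,\hat\Phi\big((tk)^{-1}\,{}^te_1\big)\,dk .$$
By (3.2) and the Iwasawa decomposition, the integral in (3.3) is a non-zero constant times
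$$\int_{N\backslash G_v}|W(g)|^2\,\hat\Phi(g^{-1}\,{}^te_1)\,|\det g|^{s-1}\,dg .\tag{3.4}$$

Let $K'$ be a principal congruence subgroup fixing $W$. Choose $\Phi$ so that $\hat\Phi$ is the characteristic function of the compact open set $K'\,{}^te_1$. Then (3.4) is an integral over $N\backslash PK'$, and on $PK'$ the function $W$ is supported on $\{|\det|=1\}$. So (3.4) is a positive constant, which proves (3). ∎

## 4. The first moments

### 4.1. The test data

Let $S_0$ be a non-empty finite set of finite places, and let $v_1\notin S_0$ be another finite place, with residue cardinality $q$. Let $S$ consist of $S_0$, $v_1$ and the archimedean places. We fix data $(f_v,\Phi_v)$ as follows:

- at $v\in S_0$, the data of Proposition 3.3 for a given supercuspidal representation $\sigma_v$;
- at $v_1$, the data of Lemma 3.2(2);
- at archimedean $v$, any $f_v\in C_c^\infty(G_v)$ and the Gaussian $\Phi_v$.

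Let $M$ be a positive integer prime to the finite places of $S$. At $v\notin S$ we take the data of Lemma 3.2(1). Write $f^M=\bigotimes_vf_v$ and $\Phi=\bigotimes_v\Phi_v$, and note that $\Phi$ does not depend on $M$. Put $S_M=S\cup\{v\mid M\}$.

We define $\mathcal P_\pi(f^M,s)$ as in Section 2.3, using the restriction of $f^M$ to $G(\mathbb A)^1$. Finally, set
$$Z(s)=Z_{v_1}\prod_{v\in S\setminus\{v_1\}}Z_v^\natural(s)\ \prod_{j=1}^n(1-q^{-z_j})\,\Lambda_F(z_j),\tag{4.1}$$
where $Z_{v_1}>0$ is the constant of Lemma 3.2(2).

**Theorem 4.1.** *There is an integer $M_0\geq1$, depending only on the data at $S$, with the following property. Let $s_1\in\mathbb C$, and let $\Omega\subset\mathbb C\setminus\{0,1\}$ be compact. For all large $M\equiv1\pmod{M_0}$ and all $s\in\Omega$,*
$$\sum_\pi\mathcal P_\pi(f^M,s)=M^{-d\ell s}Z(s),\tag{4.2}$$
$$\sum_\pi L^{S_M}(s_1,\pi)\,\mathcal P_\pi(f^M,s)=M^{-d\ell s}Z(s)+O\big(M^{-d(\ell+n\Re s_1)}\big).\tag{4.3}$$
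*Both series converge absolutely and uniformly on $\Omega$. The implied constant is independent of $M$ and of $s\in\Omega$.*

**Remark 4.2.** By the Rankin–Selberg unfolding, $\mathcal P_\pi(f^M,s)$ is $L^{S_M}(s,\pi\times\tilde\pi)/L^{S_M}(1,\pi,\mathrm{Ad})$ times a weight depending only on the components of $\pi$ at $S_M$. So (4.2) and (4.3) are harmonically weighted first moments. We will only need the divisibility given by Lemma 2.5.

The proof of Theorem 4.1 occupies the rest of this section.

### 4.2. Inserting the standard L-function

Put $\rho=d(ns_1+\ell)$. Choose $\kappa\in C_c^\infty(\mathbb R_{>0})$, supported on $\{1/2<a^{dn}<2\}$, such that
$$\kappa(1)\ne0,\qquad\int_0^\infty\kappa(a)\,a^\rho\,d^\times a=1 .$$
Define a Schwartz function $\varphi^M$ on $\mathrm{Mat}_n(\mathbb A)$ by the following components:

- $\varphi_\infty(ag)=\kappa(a)f_\infty(g)$ for $a>0$ and $g\in G(F_\infty)^1$, extended by zero to singular matrices;
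- $\varphi_v=f_v$ at the finite places of $S$;
- $\varphi_v$ is the characteristic function of $1+M\,\mathrm{Mat}_n(\mathfrak o_v)$ at $v\notin S$.

In particular $\varphi_v=\mathbf 1_{\mathrm{Mat}_n(\mathfrak o_v)}$ for $v\notin S_M$. We write $\varphi^1$ for the case $M=1$.

Suppose that $g\in G(\mathbb A)^1$ and $\varphi^M(g)\neq0$. Then $|\det g_\infty|=|\det g_{\rm fin}|^{-1}$ is a positive integer smaller than $2$, so it equals $1$. Therefore
$$\varphi^M_1=\kappa(1)f^M\quad\text{on }G(\mathbb A)^1.\tag{4.4}$$

**Lemma 4.3.** *We have*
$$\sum_\pi L^{S_M}(s_1,\pi)\,\mathcal P_\pi(f^M,s)=\int_0^\infty J(\varphi^M,a,s)\,a^\rho\,d^\times a,$$
*and the series converges absolutely and uniformly on $\Omega$.*

*Proof.* Let $s'\in\mathbb C$ have large real part, and put $\rho'=d(ns'+\ell)$. On the space of $\pi$,
$$\int_0^\infty R(\varphi^M_a)\,a^{\rho'}\,d^\times a=\int_{G(\mathbb A)}\varphi^M(g)\,|\det g|^{s'+\frac{n-1}2}\,\pi(g)\,dg .$$
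At $v\notin S_M$, the local integral is $L(s',\pi_v)\,\pi_v(\mathbf 1_{K_v})$, by the unramified computation of [GJ]. At the finite places of $S_M$, the function $\varphi_v=f_v$ is supported on $\{|\det|=1\}$. Hence
$$\int_0^\infty\mathcal P_\pi(\varphi^M_a,s)\,a^{\rho'}\,d^\times a=\Big(\int_0^\infty\kappa(a)a^{\rho'}d^\times a\Big)\,L^{S_M}(s',\pi)\,\mathcal P_\pi(f^M,s).$$
The left side is entire in $s'$ by Proposition 2.4, and the right side is entire by [GJ]. We may thus take $s'=s_1$. Proposition 2.4 then allows us to sum over $\pi$ under the integral sign. ∎

### 4.3. Removing the level

For each finite $v\in S$, the Schwartz function $X\mapsto f_v(1+X)$ is invariant under multiplication by an open subgroup of $\mathfrak o_v^\times$. Choose $M_0$ so that every $M\equiv1\pmod{M_0}$ lies in all these subgroups. *From now on we assume that $M\equiv1\pmod{M_0}$.*

Then, for every $Y\in\mathrm{Mat}_n(\mathbb A_{\rm fin})$,
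$$\varphi^M_{\rm fin}\big(1+M(Y-1)\big)=\varphi^1_{\rm fin}(Y).\tag{4.5}$$
For real $\eta$, let $\varphi^{[\eta]}$ be the function with finite part $\varphi^1_{\rm fin}$ and archimedean part $Y\mapsto\varphi_\infty(Y-\eta\cdot1)$.

**Lemma 4.4.** *Let $b>0$ and $m>0$. For $0<a\le b/M$ and $s\in\Omega$,*
$$J(\varphi^M,a,s)\ll(aM)^m,$$
*with a constant independent of $M$, $a$ and $s$.*

*Proof.* The substitution $\gamma=1+M(\gamma'-1)$ is a bijection of $\mathrm{Mat}_n(F)$ which commutes with conjugation. At the archimedean places, $a\gamma=aM\gamma'-a(M-1)$. Together with (4.5), this gives
$$\mathcal K_{\varphi^M,\,a}(x,x)=\mathcal K_{\varphi^{[\eta]},\,aM}(x,x),\qquad\eta=a(M-1).$$
Here $0\le\eta\le b$. So the archimedean parts of the functions $\varphi^{[\eta]}$ stay in a bounded subset of the Schwartz space, while their finite part is fixed. The estimate follows from Proposition 2.4. ∎

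### 4.4. The main term

**Lemma 4.5.** *There is a $b>0$ such that, for all large $M$, all $a\ge b/M$ and all $s\neq 0,1$,*
$$J(\varphi^M,a,s)=\kappa(a)\,M^{-d\ell s}Z(s).$$

*Proof.* We first show that only unipotent elements contribute. Suppose that $\varphi^M(ax^{-1}\gamma x)\neq0$, and put $X=(\gamma-1)/M$.

By (4.5), the finite part of $x^{-1}Xx$ lies in a fixed compact set. Hence the coefficients of the characteristic polynomial of $X$ lie in a fixed fractional ideal of $F$.

The archimedean part of $x^{-1}Xx$ is $(aM)^{-1}Y-M^{-1}$, with $Y$ in the compact support of $\varphi_\infty$. Its norm is $O(b^{-1}+M^{-1})$. A fractional ideal is discrete in $F_\infty$. So for $b$ and $M$ large, all the non-leading coefficients vanish, and $X$ is nilpotent.

Unipotent elements have determinant $1$, so
$$\mathcal K_{\varphi^M,a}(x,x)=\kappa(a)\sum_{\gamma\text{ unipotent}}f^M(x^{-1}\gamma x).$$
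For $\Re s>1$, inserting the definition of $E$ gives
$$J(\varphi^M,a,s)=\kappa(a)\int_{G(F)\backslash G(\mathbb A)}\ \sum_{\gamma\text{ unipotent}}\ \sum_{w\ne0}f^M(g^{-1}\gamma g)\,\Phi(wg)\,|\det g|^s\,dg .$$
By Lemma 3.2(2) at $v_1$, only pairs with $C(\gamma-1,w)$ invertible contribute. These form the free $G(F)$-orbit of $(u_0,e_1)$. The integral therefore unfolds to $\prod_vZ_v(s)$.

Since $\Re z_j>1$ for every $j$, this product converges absolutely, and it still does so with $f^M$ and $\Phi$ replaced by their absolute values. This justifies the unfolding. By Lemma 3.2(1), the product equals $M^{-d\ell s}Z(s)$. The identity extends to all $s\ne0,1$ by analytic continuation. ∎

### 4.5. Proof of Theorem 4.1

Take $b$ as in Lemma 4.5. Let $M$ be large enough for that lemma to apply, and for the support of $\kappa$ to lie in $[b/M,\infty)$.

Setting $a=1$ in Lemma 4.5, and using (4.4) and Proposition 2.4, we obtain (4.2).

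For (4.3), split the integral of Lemma 4.3 at $a=b/M$. By Lemma 4.5 and the normalization of $\kappa$, the range $a\geq b/M$ contributes exactly $M^{-d\ell s}Z(s)$. By Lemma 4.4 with $m>|\Re\rho|$, the other range contributes
$$\ll\int_0^{b/M}(aM)^m\,a^{\Re\rho}\,d^\times a\ll M^{-\Re\rho}=M^{-d(\ell+n\Re s_1)} .$$
This completes the proof. ∎

## 5. Non-vanishing

### 5.1. The order of the main term

*In this subsection we assume that $0<\Re s_2\le1/2$.* Let $r\geq0$ be the order of vanishing of $\Lambda_F$ at $s_2$.

If $s_2\neq1/2$, choose $v_1\notin S_0$ with $q^{2s_2-1}\neq1$. This excludes the places above at most one rational prime, because logarithms of distinct primes have irrational ratio. If $s_2=1/2$, any finite place $v_1\notin S_0$ will do. At the archimedean places, choose $f_v$ as in Lemma 3.2(3), with $s_0=s_2$.

**Lemma 5.1.** *With these choices, $Z(s)$ has order exactly $r$ at $s_2$.*

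*Proof.* In (4.1), the factors $Z_v^\natural$ are non-zero at $s_2$, by Lemma 3.2(3) and Proposition 3.3. The factor with $j=1$ is $(1-q^{-s})\Lambda_F(s)$. It has order $r$, because $\Re s_2>0$.

Now let $j\ge2$. At $s=s_2$ we have $\Re z_j\le0$, with equality only if $j=2$ and $\Re s_2=1/2$. On the half-plane $\Re z\leq0$, the function $\Lambda_F(z)$ has no zero, and its only pole is a simple one at $z=0$.

If $z_j\ne0$, then $1-q^{-z_j}\neq0$, either because $\Re z_j<0$ or by the choice of $v_1$. If $z_j=0$, then $j=2$ and $s_2=1/2$. In that case the simple zero of $1-q^{-z}$ cancels the pole of $\Lambda_F(z)$. So every factor with $j\geq2$ is finite and non-zero at $s_2$. ∎

### 5.2. Proof of Theorem 1.1

The functional equations of $\Lambda(s,\pi\times\tilde\pi)$ and $\Lambda_F(s)$ show that $\Lambda(s,\pi,\mathrm{Ad})$ has the same order at $s_2$ and at $1-s_2$. We may therefore assume that $\Re s_2\le1/2$.

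We first construct one representation, assuming that $S_0$ is non-empty. Take the data of Section 5.1. Differentiate (4.3) $r$ times at $s_2$, using Cauchy's formula on a small circle. By Lemma 5.1,
$$\sum_\pi L^{S_M}(s_1,\pi)\,\mathcal P_\pi^{(r)}(f^M,s_2)=M^{-d\ell s_2}Z^{(r)}(s_2)+O\big(M^{-d(\ell+n\Re s_1)}\big),$$
with $Z^{(r)}(s_2)\ne0$. Since $\ell\,\Re s_2<\ell+n\Re s_1$, the right side is non-zero for $M$ large. So some $\pi$ satisfies
$$L^{S_M}(s_1,\pi)\neq0\qquad\text{and}\qquad\mathcal P_\pi^{(r)}(f^M,s_2)\ne0 .$$

Local $L$-factors have no zeros, so the first condition gives assertion (2), for the finite part as well.

By the second condition, $f^M$ acts non-trivially on $\pi$. Proposition 3.3(2) then gives assertion (1).

The second condition also shows, by (4.4) and Lemma 2.5, that $\Lambda(s,\pi\times\tilde\pi)$ vanishes to order at most $r$ at $s_2$. This is assertion (3).

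Finally, let $S_0$ be arbitrary, and fix a finite place $v'\notin S_0$. The group $G_{v'}$ has infinitely many supercuspidal representations, no two of which are twists of one another. For example, take automorphic inductions of regular characters $\chi$ of the unramified extension of degree $n$, with $\chi/\chi^{\rm Frob}$ of unbounded conductor. Apply the construction above to $S_0\cup\{v'\}$, with each of these as $\sigma_{v'}$. The resulting representations satisfy (1)–(3), and no two of them are twists of one another. ∎
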